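# Scaling limit for the critical SIS epidemic in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basak, Durrett and Foxall showed that the critical partner model, like the SIS epidemic on a complete graph, converges to Feller's diffusion with a logistic drift. We find the process that replaces this diffusion when the population lives in the plane or in space, where the formal limiting equation has no meaning. For $d=2,3$ we prove that the SIS epidemic on $\mathbb Z^d$ with $N$ individuals per site converges on the time scale $N^{2/(4-d)}$, after a divergent shift of the infection rate. The limit is a continuous, self-dual, measure-valued Markov process. It does not depend on the contact kernel, it is not a superprocess, and it has a phase transition. Extinction times converge as well. This constructs the field theory of directed percolation in two and three space dimensions. The main tool is a sign inequality for the cumulants of oriented percolation.

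## 1 Introduction

In the spatial SIS epidemic each site of $\mathbb Z^d$ holds a village of $N$ individuals. Time is discrete and an infection lasts one step. Contacts follow a symmetric, finitely supported probability distribution $J$ on $\mathbb Z^d$. We assume that $J(0)>0$, that the support generates $\mathbb Z^d$, and that the covariance is $\sigma^2$ times the identity.

An individual of village $x$ who is infected at step $j$ causes each individual of village $y$ to be infected at step $j+1$ with probability $1-e^{-\lambda J(y-x)/N}$, all independently. Immediate reinfection is allowed, so the model is an oriented percolation. Let $I_x(j)$ be the number infected in village $x$, and let $\lambda_c(N)$ be the threshold for survival. Put
$$T=(N\sigma^d)^{2/(4-d)},\qquad h=1/(\sigma\sqrt T),\qquad\text{so that}\quad Nh^{-d}=T^2. \tag{1}$$
The *cell* of village $x$ is the half-open cube of side $h$ centred at $hx$. Let $X^N_t$ be the measure with density $u=TI_x(\lfloor Tt\rfloor)/N$ on this cell. Each infected individual then has mass $1/T$.

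**Example: a single village.** If $d=0$ then $T=\sqrt N$. For $\lambda=1+\theta/T$, the change of $u$ in one step has mean about $(\theta u-u^2/2)/T$ and variance about $u/T$. The limit is
$$du=(\theta u-\tfrac12u^2)\,dt+\sqrt u\,dB.$$
Dolgoarshinnykh and Lalley [6] obtained such a diffusion for the complete graph. Basak, Durrett and Foxall [2] proved that, up to constants, it also describes the critical partner model and its extinction time.

For $d\ge1$ the same calculation leads formally to
$$\partial_tu=\tfrac12\Delta u+\theta u-\tfrac12u^2+\sqrt u\,\dot W. \tag{2}$$
Physicists call this Reggeon field theory. They use it to describe critical epidemics and directed percolation [5, 13]. For $d=1$ it is a genuine stochastic PDE. Mueller and Tribe [18] derived it from the long-range contact process, and Lalley [14] treated a village model.

For $d\ge2$ solutions should be singular measures, so $u^2$ is undefined. The known SIS limit theorems concern shorter time scales, where competition leaves only a constant drift. Durrett and Perkins [8] obtained super-Brownian motion. Van der Hofstad and Sakai [11] proved Gaussian behaviour for $d\le4$ up to, but excluding, the analogue of the scale (1). Interacting limits are known in $d=2,3$ for less singular interactions, namely SIR epidemics [15] and competition between two species [9]. To our knowledge no process corresponding to (2) has been constructed in these dimensions.

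**Some notation.** From now on $d\in\{2,3\}$. Let $\mathcal M$ be the set of measures $f$ on $\mathbb R^d$ with
$$\|f\|=f(\mathbb R^d)+\sup_{x,r}r^{-3/2}f(B(x,r))<\infty .$$
Nonnegative functions are identified with the measures of which they are densities. Under $\mathbb P_f$, the individuals of a village are initially infected independently with probability $1-\exp(-h^{-d}f(\text{cell})/T)$. Constants $c,C$ may depend on $d$, $J$ and other fixed parameters, but never on $N$ or on the variable $m$ introduced below.

Fix a sufficiently large constant $m_0$. Let $\lambda_N$ be the value of $\lambda$ at which an outbreak started by one individual has mean total size $T/m_0$.

**Theorem 1.** *Let $\theta\in\mathbb R$, $\lambda=\lambda_N+\theta/T$ and $f\in\mathcal M$. Under $\mathbb P_f$, $X^N$ converges in distribution to a process $X$, in the Skorokhod space over the vague topology. Finite-dimensional distributions also converge for the weak topology. Moreover:*

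1. *$X$ is a Markov process with continuous paths, and $X_t\in\mathcal M$ a.s. for each $t$.*
2. *The law of $X$ does not depend on $J$, provided the same $m_0$ is used.*
3. *$X$ is self-dual: $\mathbb E_fe^{-\langle X_t,\phi\rangle}=\mathbb E_\phi e^{-\langle X_t,f\rangle}$ for $f,\phi\in C_c^+(\mathbb R^d)$.*
4. *$X$ does not have the branching property. In particular it is not a super-Brownian motion.*

**Theorem 2.** *In the setting of Theorem 1, the extinction time of $X^N$ converges in distribution on $[0,\infty]$ to $\zeta=\inf\{t:X_s=0\text{ for all }s\ge t\}$.*

The next result shows that this window contains the critical point. It also shows that $T(\lambda_N-1)\to\infty$, so the linear term in (2) needs an infinite renormalization.

**Theorem 3.** *For large $N$ we have $0\le T(\lambda_c(N)-\lambda_N)\le C$, and*
$$\lambda_c(N)=1+\frac{\log N}{8\pi\sigma^2N}+O\Big(\frac1N\Big)\qquad(d=2),$$
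$$\lambda_c(N)=1+\frac1{2N}\sum_{j\ge1}J^{*2j}(0)+O\Big(\frac{\log N}{N^2}\Big)\qquad(d=3).$$
*If $\theta\le0$ then $\zeta<\infty$ a.s. If $\theta$ is large then $\mathbb P_f(\zeta=\infty)>0$ for suitable $f\in C_c^+$.*

So at $\lambda=\lambda_c(N)$ the processes are tight, and every limit point is one of those in Theorem 1. We do not prove that $T(\lambda_c-\lambda_N)$ converges. Nor do we treat continuous time or a spatial version of the partner model itself.

Theorem 1 is the epidemic counterpart of the convergence of the Ising–Kac model to $\Phi^4_2$ [17], but the method is different. The correlation functions satisfy an exact flow equation in $\lambda$, of the type introduced by Polchinski [20]. Lemma 1, which we believe is new, gives every term of this equation a sign. It is an analogue of Shlosman's theorem for the Ising model [22]. Its inductive step is modelled on the alternating-sign property of the repulsive lattice gas [21].

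We borrow several other ideas. Tree bounds come from [1, 4], and the continuity argument in the physical mass comes from [3]. Differential flows for percolation moments are used in [12]. Uniqueness through approximate duality appears in [19].

**Workflow.** There are seven steps.

1. **Lemma 7.** Bound all correlation functions by tree diagrams for $\lambda\le\lambda_N$.
2. **Lemma 8.** Extend the bounds through the critical window, for bounded times.
3. **Lemma 9.** Show that $\|X^N_t\|$ is unlikely to be large.
4. **Lemma 10.** Show that over a short time $\delta$ the Laplace functional is independent of $N$ up to $O(\delta^2)$.
5. **Lemma 11.** Use duality to exchange two models one time slab at a time.
6. **Lemma 12.** Prove tightness, and show that small masses die quickly.
7. **Lemma 13.** Prove survival for large $\theta$.

Sections 2 and 3 contain the tools, whose proofs are in the Appendix. Section 4 states the lemmas and deduces the theorems. The remaining sections prove the lemmas.

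## 2 Correlation functions

**Lemma 1 (Alternating signs).** *Let $\mathcal G$ be a finite directed acyclic graph. Call some vertices without incoming edges sources, and some other vertices without outgoing edges sinks. Let vertex $u$ be open with probability $p_u$, independently. Let $Z(\mathcal G)$ be the probability that no open path leads from a source to a sink. Write $p_u=-s_u$ at the sources and sinks, and keep the other $p_u\in[0,1]$ fixed. Then the Taylor series of $-\log Z(\mathcal G)$ in the variables $s_u$ has nonnegative coefficients.*

Let $\mathbb L=h\mathbb Z^d\times T^{-1}\mathbb Z$, with points $z=(x,t)$. The integral $\int dz$ gives each point weight $h^d/T$, and $\int dx$ gives each site weight $h^d$. Convolution on $\mathbb L$ is written $*$, and its unit is $\mathbf 1$. Define $\mathsf J$ by
$$\mathsf J*F(x,t)=\sum_yJ(y)F(x-hy,t-1/T).$$
We use the parameter $\beta=T\lambda$.

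Attach a source and a sink to each individual at each time. At location $z$ these are open with probabilities $1-e^{-a(z)/T}$ and $1-e^{-a'(z)/T}$. For finitely supported $a,a'$, let $Z(a,a')$ be the probability that no open source is connected to an open sink.

Let $S$ be a list of $n=p+q$ points of $\mathbb L$, with $p$ marked as sources and $q$ as sinks. Set
$$v(S)=v_{p,q}(S)=(-h^{-d})^n\,\partial^S(-\log Z)(0,0).$$
Here $\partial^S$ differentiates in $a$ at the sources and in $a'$ at the sinks. Lemma 1, with the random edges subdivided, gives $v\ge0$. Clearly $v=0$ unless $p,q\ge1$.

The two-point function $\tau=v_{1,1}$ is a kernel on $\mathbb L$. If $\xi_t$ is the number infected at time $t$ in an outbreak from one individual, then
$$\int v_{1,q}\,dx_1\cdots dx_q=T^{1-q}\,\mathbb E\,\xi_t^q,$$
where the source is at time $0$ and the sinks are at time $t$. In particular $\chi=\int\tau$ is the mean outbreak size divided by $T$.

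Put $Z^N_t(f,f')=\mathbb E_f\exp(-\langle X^N_t,f'\rangle)$. This makes sense for a measure $f'$, because $X^N_t$ has a density that is constant on cells. For a function $w$ of lists, let $w[f,f']$ be its integral with sources at time $0$ distributed by $f$ and sinks at time $\lfloor Tt\rfloor/T$ distributed by $f'$. Then, whenever the series converges absolutely,
$$-\log Z^N_t(f,f')=\sum_{p,q\ge1}\frac{(-1)^{p+q}}{p!\,q!}\,v_{p,q}[f,f']. \tag{3}$$

Let $z$ denote an extra sink and $z_y=z+(hy,1/T)$ an extra source. Define *gluing* and the *trace* by
$$(w\#w')(S_1,S_2)=\int dz\sum_yJ(y)\,w(S_1,z)\,w'(S_2,z_y),$$
$$\operatorname{tr}w(S)=\int dz\sum_yJ(y)\,w(S,z,z_y).$$

**Lemma 2 (Flow equation).** *We have*
$$\partial_\beta v(S)=\sum_{S_1\sqcup S_2=S}(v\#v)(S_1,S_2)-\operatorname{tr}v(S). \tag{4}$$
*At $\beta=0$, $v_{p,q}=c_{p,q}T^{3-2n}\prod_{i=2}^n\mathbf 1(z_i-z_1)$. Here $c_{1,q}=c_{p,1}=1$ and $0\le c_{p,q}\le C^np!\,q!$.*

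For $n\ge3$, the terms of (4) with $|S_1|=1$ or $|S_2|=1$ are called *leg terms*. Each convolves one argument of $v$ with $\mathsf J*\tau$.

**Lemma 3.** *Let $Y_0=f$, and let $Y_s=\lambda J*X^N_{s-1/T}$ be the force of infection. For lattice times $s,t$ and for $\phi\ge0$,*
$$Z^N_t(f,f')=Z^N_t(f',f),\qquad Z^N_{s+t}(f,f')=\mathbb E_fZ^N_t(Y_s,f'), \tag{5}$$
$$\mathbb E_fe^{\langle X^N_t,\phi\rangle}\le\exp\sum_{q\ge1}v_{1,q}[f,\phi]/q!. \tag{6}$$

## 3 Tree diagrams

For $m\le T$ define the free propagator
$$G_m(hx,j/T)=h^{-d}(1-m/T)^jJ^{*j}(x),\qquad j\ge0,$$
with $G_m=0$ at negative times. Then $G_T=\mathbf 1/T$ and $-\partial_mG_m=G_m*\mathsf J*G_m$. For $m>0$ we have $\int G_m=1/m$. For $m\le s$ let
$$U_{s,m}=\exp_*\Big(\int_m^s\mathsf J*G_r\,dr\Big)=\mathbf 1+(s-m)\,\mathsf J*G_m .$$
With $|z|=h+|x|+|t|^{1/2}$, put
$$H_m(z)=|z|^{-d}(1+\sqrt m\,|z|)^{-5},\qquad\Gamma_m=1_{\{t\ge0\}}H_m,\qquad g(m)=m^{d/2-2}.$$
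The number $g(m)$ measures the strength of the interaction on the time scale $1/m$.

**Lemma 4.** *Let $1\le m\le s\le T$.*

(a) *$G_m\le C\Gamma_m$, $\ \mathsf J*\Gamma_m\le C\Gamma_m$, $\ \int H_m\le C/m$, and $H_m*H_m*H_m\le Cg(m)$.*

(b) *$\Gamma_m(z)\Gamma_m(z')\le C\,\Gamma_m(z+z')\,(\Gamma_m(z)+\Gamma_m(z'))$.*

(c) *$H_s*H_m\le Cs^{-1}H_m$, and $H_m*H_m\le Cm^{-1}\min(1,\sqrt m|z|)^{7/4}H_m$. Consequently $\int_m^T\Gamma_s*\Gamma_s\,ds\le C\Gamma_m$.*

(d) *$U_{s,m}*\Gamma_s\le C\Gamma_m$. If $|F|\le\Gamma_s$, $F$ is even in $x$ and $\int F=0$, then $|U_{s,m}*U_{s,m}*F|\le C\Gamma_m$.*

(e) *For all $A,\epsilon>0$ and $j\ge0$, $\ \Gamma_m*(\mathsf J*\Gamma_m)^{*j}\le C_{A,\epsilon}(\epsilon/m)^j\,\Gamma_m$ on $\{t\le A/m\}$.*

A *tree on $S$* is a directed tree whose leaves are the entries of $S$. Edges point away from sources and towards sinks. Each internal vertex has degree at least three, with at least one incoming and one outgoing edge. A vertex of degree three is *splitting* if it has two outgoing edges, and *merging* otherwise. The tree is *binary* if all internal degrees are three.

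Given a kernel on each edge, the value of a tree is the product of these kernels, integrated over the positions of the internal vertices. Let $\mathcal T_m(S)$ be the sum over binary trees with $\Gamma_m$ on each edge. For $n=2$ this is $\Gamma_m$. The *span* of $S$ is the largest difference between its times.

For a measure $f$ placed on a time slice, let $\kappa_m(f)=\sup H_m*H_m*f$. If $B$ is a cube of side $r\ge h$, Lemma 4(c) gives
$$\kappa_m(f)\le C\|f\|m^{-1/4},\qquad\kappa_m(\phi)\le C\|\phi\|_\infty/m,\qquad\kappa_m(1_B)\le Cm^{-1/8}r^{7/4}. \tag{7}$$

**Lemma 5.** (a) *$\mathcal T_m\#\mathcal T_m\le Cm^{-1}\mathcal T_m$ and $\operatorname{tr}\mathcal T_m\le C_n\,g(m)\,m^{-1}\mathcal T_m$.*

(b) *With $p$ sources and $q$ sinks,*
$$\mathcal T_m[f,f']\le C^np!\,q!\;\kappa_m(f)^{p-1}\kappa_m(f')^{q-1}\,\Gamma_m[f,f'].$$

The last tool solves the flow equation when the trace is dropped.

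**Lemma 6.** *Given kernels $\mathsf t_\beta\ge0$ supported in $t\ge0$, put*
$$K_\beta=G_T*\exp_*\Big(\int_0^\beta\mathsf J*\mathsf t\Big),\qquad K'_\beta=\int_0^\beta K*\mathsf J*K.$$
*For $n\ge3$ let $\Theta(S)$ be the sum over all trees on $S$, with $K_\beta$ on the leaf edges and $K'_\beta$ on the others. A vertex with $p$ incoming and $q$ outgoing edges has weight $c_{p,q}T^{3-p-q}$.*

(a) *$\Theta$ has the initial value in Lemma 2. It solves (4) with the trace omitted and with $\mathsf t$ in place of $\tau$. If $\mathsf t=\tau$, then $v\le\Theta$.*

(b) *If $K_\beta,K'_\beta\le B\,\Gamma_m$ for $t\le t_0$, where $B\ge1$, then $\Theta\le(CB^2)^n\mathcal T_m$ on spans at most $t_0$.*

Taking $\mathsf t_\beta=G_{T-\beta}$ and $\beta=T-m$ gives $K=G_m$ and $K'=G_m-G_T$. We call the resulting functions $\bar v_m$, and set $\bar v_m=G_m$ for $n=2$.

## 4 Workflow and scaling limits

### 4.1 Step 1: the subcritical side

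We parametrize by the *mass* $m=1/\chi$. Write $\beta(m)$ for the corresponding value of $\beta$, and $R_m=-dm/d\beta$. Thus $\beta(T)=0$ and $\beta(m_0)=T\lambda_N$.

**Lemma 7 (Step 1).** *If $m_0$ is large, then for $m_0\le m\le T$ and $\beta=\beta(m)$,*
$$|R_m-1|\le Cg(m),\qquad v\le C^n\mathcal T_m,\qquad|v-\bar v_m|\le C_n\,g(m)\,\mathcal T_m .$$

### 4.2 Step 2: bounded times in the window

**Lemma 8 (Step 2).** *Let $A\ge1$, $m_0\le m\le T$ and $\beta=\beta(m)+\Delta$ with $\Delta\le Am$. On spans at most $A/m$ we have $v\le C_A^n\mathcal T_m$. If $\Delta\ge0$, then also $|v-\bar v_{m-\Delta}|\le C_{A,n}\,g(m)\,\mathcal T_m$ there.*

We record three consequences. Let $t\le A/m$. If $\kappa_m(f)$ and $\kappa_m(|\phi|)$ are at most $c_A$, then (3) and Lemma 5(b) give
$$\big|\log Z^N_t(f,\phi)+\tau[f,\phi]\big|\le C_A\big(\kappa_m(f)+\kappa_m(|\phi|)\big)\,\Gamma_m[f,|\phi|]. \tag{8}$$
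If $\phi\ge0$ and $\kappa_m(\phi)\le c_A$, then for every $f$, (6) gives
$$\mathbb E_fe^{\langle X^N_t,\phi\rangle}\le\exp\big(C_A\Gamma_m[f,\phi]\big). \tag{9}$$

Say that $\beta$ is *in the window* if $\beta-\beta(m_0)$ is bounded in $N$. In that case $\Delta=\int_{m_0}^mds/R_s+O(1)=m+O(\sqrt m)$. So for large $m\le T$,
$$|v-\bar v_0|\le Cm^{-1/2}\mathcal T_m\qquad\text{for }n=2,3,\text{ on spans at most }1/m. \tag{10}$$

### 4.3 Step 3: regularity of the state

**Lemma 9 (Step 3).** *Let $\beta$ be in the window, and fix $\Lambda,t_0,c_0>0$. If $\|f\|\le\Lambda$, $1/T\le\delta\le1$ and $\delta/2\le t\le t_0$, then*
$$\mathbb P_f\big(\|X^N_t\|>c_0\,\delta^{-1/16}\big)\le C\delta^2 .$$

### 4.4 Step 4: short times

A *sequence of models* has $N\to\infty$, with kernels $J$ taken from a fixed finite set. Write $\operatorname{osc}=\limsup-\liminf$ along the sequence. Call parameters $\beta_N$ *tuned* if they are in the window and
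$$\operatorname{osc}(\beta_N-\beta(m))\le C_km^{-k}\qquad\text{for all }k\text{ and all }m\ge m_0 .$$
Continuity in a measure always refers to the bounded Lipschitz metric.

**Lemma 10 (Step 4).** (a) *$\operatorname{osc}R_m\le C_km^{-k}$ for all $k$ and all $m\ge m_0$.*

(b) *Let $\beta_N$ be tuned and let $\delta$ be small. On the set where $t\in[\delta/2,3\delta]$ and $\|f\|,\|f'\|\le\delta^{-1/16}$, there is a uniformly continuous function $\mathcal Z_t(f,f')\in[0,1]$ such that*
$$\limsup_N\ \sup\,|Z^N_t(f,f')-\mathcal Z_t(f,f')|\le C\delta^2 .$$

### 4.5 Step 5: convergence of Laplace functionals

**Lemma 11 (Step 5).** *Let $\beta_N=\beta(m_0)+\theta$ and $t_N\to t>0$. Along every sequence of models, $Z^N_{t_N}(f,f')$ converges uniformly on norm-bounded subsets of $\mathcal M\times\mathcal M$. The limit $Z_t$ is continuous on these sets.*

### 4.6 Step 6: paths and extinction

**Lemma 12 (Step 6).** *Let $\beta$ be in the window.*

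(a) *For $f\in\mathcal M$ and $\phi\in C_c^\infty$, the processes $\langle X^N_t,\phi\rangle$ are tight under $\mathbb P_f$. Their limits are continuous and start from $\langle f,\phi\rangle$.*

(b) *For each $\delta>0$, $\ \mathbb P(\xi_\delta>0)\le C_\delta/T$.*

*Proof of Theorem 1.* Let $f_N\to f$ weakly, with bounded norms. The bound $\tau\le C\Gamma_{m_0}$ of Lemma 8 controls the expected mass of $X^N_t$, and its expected mass outside large balls. So $X^N_t$ is tight in the weak topology under $\mathbb P_{f_N}$. By Lemma 11 it converges in law, and the limit has Laplace functional $Z_t(f,\cdot)$. By Lemma 9 the norms $\|X^N_t\|$ are tight, so the limit lies in $\mathcal M$.

The evolution after time $t$ starts from $\lambda J*X^N_t$, which has the same limit and tight norms. Induction gives convergence of finite-dimensional distributions to those of a Markov process. Lemma 12(a) gives tightness of the paths and continuity of the limit.

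Part 2 follows by applying Lemma 11 to a sequence that alternates between two kernels. Part 3 follows from (5).

For part 4, fix a nonzero $f\in C_c^+$ and a small $t$. By (3) and Lemma 8, the functions $-\log Z^N_t(af,bf)$ are analytic and uniformly bounded near $a=b=0$. Hence their Taylor coefficients converge. By (10), the limiting coefficient of $a^2b$ is $-\frac t2\int f^3+o(t)$, which is not zero. So $\log Z_t$ is not additive in the initial measure. ∎

*Proof of Theorem 2.* Zero is absorbing, so $\mathbb P(\zeta\le t)=\mathbb P(X_t=0)$. Convergence of the total mass gives
$$\limsup_N\mathbb P(X^N_t=0)\le\mathbb P(X_t=0).$$
By Lemma 12(b) and the Harris inequality,
$$\liminf_N\mathbb P(X^N_{t+\delta}=0)\ge\lim_N\mathbb E\,(1-C_\delta/T)^{T\langle X^N_t,1\rangle}\ge\mathbb P(X_t=0).$$
Since $t,\delta>0$ are arbitrary, the result follows. ∎

### 4.7 Step 7: the phase transition

**Lemma 13 (Step 7).** *There are $\theta_1<\infty$ and $f\in C_c^+$ such that, for $\lambda\ge\lambda_N+\theta_1/T$ and large $N$, the epidemic survives forever with $\mathbb P_f$-probability at least $1/2$.*

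*Proof of Theorem 3.* Since $\chi<\infty$ at $\lambda_N$, we have $\lambda_N\le\lambda_c$. Lemma 13 gives $\lambda_c\le\lambda_N+\theta_1/T$. Together with Theorem 2, it also gives survival of $X$ for $\theta\ge\theta_1$.

If $\theta\le0$, then $\tau\le C\Gamma_{m_0}$ at all times. By Lemma 12(b),
$$\mathbb P_f(X^N_{t+1}\ne0)\le C\,\mathbb E_f\langle X^N_t,1\rangle\le Ct^{-5/2}.$$
So $\zeta<\infty$ a.s. The expansions are proved for $\lambda_N$ in Section 12, and $1/T$ is within their error terms. ∎

## 5 Step 1: tree bounds for $m\ge m_0$

Write $L=\operatorname{tr}v_{2,2}\ge0$. Then
$$0\le\partial_\beta\tau=\tau*\mathsf J*\tau-L,\qquad R_m=1-m^2\!\int\! L. \tag{11}$$
The mean $\mathbb E\,\xi_t$ is submultiplicative and $J$ has finite range. So, while $\chi<\infty$, $\tau$ decays exponentially, locally uniformly in $\beta$. It follows that $\chi$ increases continuously to infinity. The quantities in the following hypothesis are also continuous.

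**Continuity argument.** Suppose that for all $s\in[m,T]$,
$$|R_s-1|\le g(s)^{1/2},\qquad|\tau_s-G_s|\le g(s)^{1/2}\,\Gamma_s, \tag{12}$$
where $\tau_s$ is $\tau$ at $\beta(s)$. Both left sides vanish at $s=T$.

Apply Lemma 6 with $\mathsf t=\tau$. Then $K_{\beta(m)}=G_m*\exp_*(E)$, where
$$E=\int_m^T\mathsf J*(\tau_s/R_s-G_s)\,ds .$$
By Lemma 4(c),
$$|E|*\Gamma_m\le C\,\Gamma_m\int_m^Tg(s)^{1/2}\,\frac{ds}s\le C\,\Gamma_m .$$
Hence $K_{\beta(m)}\le C\Gamma_m$, and the same holds with any $s\in[m,T]$ in place of $m$. Lemma 4(c) then gives $K'_{\beta(m)}\le C\Gamma_m$. Therefore $v\le C^n\mathcal T_m$. Lemma 5(a) gives $L\le Cg(m)m^{-1}\Gamma_m$, and so $|R_m-1|\le Cg(m)$.

Let $D_m=\tau_m-G_m$. By (11), $-\partial_mD=2G*\mathsf J*D+F$, where
$$F=D*\mathsf J*D+(R^{-1}-1)\,\tau*\mathsf J*\tau-R^{-1}L. \tag{13}$$
Thus, for $m\le M\le T$,
$$D_m=U_{M,m}^{*2}*D_M+\int_m^MU_{s,m}^{*2}*F_s\,ds. \tag{14}$$
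Our choice of parameter makes $\int D_s=0$ for every $s$, and hence $\int F_s=0$. Also $F_s$ is even in $x$, and $|F_s|\le Cg(s)s^{-1}\Gamma_s$. Take $M=T$ and apply Lemma 4(d). This gives $|D_m|\le Cg(m)\Gamma_m$.

If $m_0$ is large, we have improved both bounds in (12) by a factor two. So (12) holds down to $m=m_0$. This proves Lemma 7, apart from its last bound for $n\ge3$.

**Higher functions.** Let $U^{\otimes n}$ denote convolution with $U$ on every leg. Equation (4) gives
$$v_m=U_{M,m}^{\otimes n}v_M+\int_m^MU_{s,m}^{\otimes n}F^{(n)}_s\,ds. \tag{15}$$
Here $F^{(n)}$ is the sum of three kinds of terms:

- the leg terms, with $\tau$ replaced by $R^{-1}\tau-G$;
- the term $-R^{-1}\operatorname{tr}v$;
- $R^{-1}$ times the gluings with $|S_1|,|S_2|\ge2$.

The first two kinds are bounded by $C_ng(s)s^{-1}\mathcal T_s$. The third involves only functions of fewer than $n$ points.

The function $\bar v$ satisfies (15) with only the third kind, with $R=1$, and with the same value at $M=T$. Moreover $U_{s,m}^{\otimes n}\mathcal T_s\le C_n\mathcal T_m$ by Lemma 4(d). Subtract the two equations and use induction on $n$. This gives $|v_m-\bar v_m|\le C_ng(m)\mathcal T_m$. ∎

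## 6 Step 2: crossing the window

If $\Delta<0$, apply Lemma 7 at a larger mass. So assume $\Delta\ge0$.

By (11), $\partial_\beta\tau\le\tau*\mathsf J*\tau$. Hence
$$\tau\le\sum_{j\ge0}\Delta^j\,\tau_m*(\mathsf J*\tau_m)^{*j}.$$
Lemma 4(e) gives $\tau\le C_A\Gamma_m$ for $t\le A/m$. The same lemma bounds
$$K_\beta=K_{\beta(m)}*\exp_*\Big(\int_{\beta(m)}^\beta\mathsf J*\tau\Big)$$
by $C_A\Gamma_m$ there. Then $K'_\beta\le C_A\Gamma_m$ as well, since $\Delta\,\Gamma_m*\Gamma_m\le CA\Gamma_m$. Lemma 6 gives the first claim.

Next, the extra points in (4) contribute only when they lie within the time range of $S$. Indeed, in any tree the sink $z$ is reached from some source, and that source cannot be the later point $z_y$. Similarly, $z_y$ leads to a sink other than $z$. So (4) is a closed system on spans at most $A/m$.

Let $e_n(\Delta)$ be the supremum of $|v-\bar v_{m-\Delta}|/\mathcal T_m$ over such lists with at most $n$ points. On these spans $\bar v_{m-\Delta}\le C\mathcal T_m$. Lemmas 5(a) and 7 give
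$$e_n(\Delta)\le Cg(m)+\frac Cm\int_0^\Delta\big(e_n(\Delta')+g(m)\big)\,d\Delta' .$$
Gronwall's inequality proves the second claim. ∎

## 7 Step 3: bounding $\|X^N_t\|$

Apply (9) with $m=m_0$ and $A$ large. For each $r=2^jh\le1$, partition space into cubes $B$ of side $r$ made of cells. Put $\alpha(B)=\Gamma_{m_0}[f,1_B]$. We have
$$\int\Gamma_{m_0}(x,t)\,dx\le C\log(2/\delta),\qquad\sup_x\,\Gamma_{m_0}*f(x,t)\le C\delta^{3/4-d/2}.$$
Therefore $\sum_B\alpha(B)\le C\log(2/\delta)$, and
$$\alpha(B)\le Cr^{3/2}\min\{\log(2/\delta),\,(r/\sqrt\delta)^{d-3/2}\}\le Cr^{3/2}(r/\delta)^{1/100}.$$

Let $a=c\,r^{-3/2}(\delta/r)^{1/100}$, with $c$ small. By (7), $\kappa_{m_0}(a1_B)\le c_A$. Also $a\alpha(B)\le C$. Hence
$$\mathbb E_f\big(e^{aX^N_t(B)}-1\big)\le Ca\,\alpha(B).$$
Fix $c_1>0$. By Markov's inequality, the probability that $X^N_t(B)>c_1\delta^{-1/16}r^{3/2}$ for some $B$ is at most
$$C\sum_rr^{-2}\exp\big(-c\,\delta^{-1/20}r^{-1/100}\big)\le C\delta^2 .$$
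The total mass is treated in the same way, with $\phi\equiv c\,\delta^{1/100}$. Balls of radius less than $h$ are then controlled because the density is constant on cells. ∎

## 8 Step 4: the short-time limit

### Diagrams

A *diagram* is obtained from binary trees by finitely many gluings and traces. Each edge of these trees carries either $G_T$, or $G_s$ for some fixed $s\ge1$. A diagram $w$ defines a function $w^N$ on each lattice of our sequence.

**Claim.** *The values $w^N[f,f']$ converge uniformly for $t$ in compact subsets of $(0,\infty)$ and for $f,f'$ of bounded norm. The limit is uniformly continuous there. If $n=2$, then $\int w^N$ also converges.*

To see this, replace $H_1$ by $H^+=(1+|z|^{-1/10})H_1$. This function is still decreasing and doubling in $|z|$, and it is bounded in $L^1\cap L^{3/2}$ uniformly in $N$. Also $H^+*H^+\le C|z|^{-5/4}$ near the origin, so $H^+*H^+*f\le C\|f\|$. The proof of Lemma 5 uses nothing else. So the quantities in the Claim stay bounded when every edge is replaced by $1_{\{t\ge0\}}H^+$.

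Consequently, removing displacements of length at most $\eta$ from all edges, by a continuous cutoff, costs $O(\eta^{1/10})$ for large $N$. After the cutoff, the edges $G_T$ vanish. By the local central limit theorem, the edges $G_s$ converge uniformly to the cut-off version of $e^{-st}$ times the heat kernel. They also have uniform integrable bounds. So the cut-off diagram converges uniformly to a bounded, uniformly continuous function. The Claim follows.

### Distance to diagrams

For a sequence $w=(w^N)$ put
$$\|w\|_m=\limsup_N\sup_S\frac{|w^N(S)|}{\mathcal T_m(S)} .$$
Let $\operatorname{dist}_m(w)$ be the distance in this seminorm from $w$ to the linear span of the diagrams. That span is closed under gluing and traces. So Lemma 5(a) gives
$$\operatorname{dist}_m(w\#w')\le\frac Cm\big(\operatorname{dist}_m(w)\,\|w'\|_m+\|w\|_m\operatorname{dist}_m(w')\big),$$
$$\operatorname{dist}_m(\operatorname{tr}w)\le\frac{C_n\,g(m)}m\operatorname{dist}_m(w).$$
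For scalars $c_N$ we have
$$\operatorname{dist}_m(cw)\le\operatorname{osc}(c)\,\|w\|_m+\limsup|c_N|\operatorname{dist}_m(w).$$
Lemma 4(d) gives $\operatorname{dist}_m(U_{s,m}^{\otimes n}w)\le C_n\operatorname{dist}_s(w)$ for $n\ge3$.

The last bound also holds for $n=2$, provided $w$ is even and $\int w^N=0$. Indeed, let $w_0$ be a nearly optimal combination of diagrams, and replace it by $w_0-(\int w_0^N)\,sG_s$. This changes the distance by a bounded factor. The new coefficient converges, by the Claim. The remainder is now even with integral zero, so Lemma 4(d) applies.

*Proof of Lemma 10(a).* Let $\rho_n(m)$ be the largest value of $\operatorname{dist}_m(v_{p,q})$ over $p+q=n$, at $\beta=\beta(m)$. Let $\rho_R(m)=\operatorname{osc}R_m$. Since $\bar v_m$ is a combination of diagrams, Lemma 7 gives $\rho_n\le C_ng$. By (11) and the Claim,
$$\rho_R\le Cg\,\rho_4 .$$

Now apply $\operatorname{dist}_m$ to (14) and (15), with $M$ fixed. By (4) the integrands are Lipschitz in $s$, uniformly in $N$, so the seminorm may be taken inside the integrals. The boundary terms contribute $O(g(M))$. Letting $M\to\infty$ gives
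$$\rho_2(m)\le C\int_m^\infty\big(g\rho_2+\rho_R+g\rho_4\big)\frac{ds}s,$$
$$\rho_n(m)\le C_n\int_m^\infty\Big(\sum_{n'<n}\rho_{n'}+\rho_R+g\rho_n+g\rho_{n+2}\Big)\frac{ds}s\qquad(n\ge3).$$
Suppose that $\rho_n=O(g^k)$ for every $n$. Then these inequalities give the bound $O(g^{k+1})$, first for $\rho_R$, then for $\rho_2$, and then for $\rho_3,\rho_4,\dots$ in turn. Since $g(m)\le m^{-1/2}$, we conclude that
$$\rho_n(m)+\rho_R(m)\le C_{n,k}\,m^{-k}\qquad\text{for all }n,k. \tag{16}$$
∎

*Proof of Lemma 10(b).* Put $m=1/\delta$ and $\Delta_N=\beta_N-\beta(m)$. Then $\Delta_N\in[0,2m]$ and $\operatorname{osc}\Delta_N\le C_km^{-k}$.

For $y\in[0,1]$ define $\rho'_n(y)$ like $\rho_n(m)$, but at $\beta(m)+y\Delta_N$ and using only spans at most $3/m$. Equation (4) is closed on these spans. With Lemma 8 and (16), it gives
$$\rho'_n(y)\le C_{n,k}m^{-k}+C_n\int_0^y\Big(\sum_{n'\le n}\rho'_{n'}+g(m)\,\rho'_{n+2}\Big).$$
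Start from $\rho'_n\le C_n$. Each pass of Gronwall's inequality through $n=2,3,\dots$ gains a factor $g(m)$. Hence $\rho'_n(1)\le C_{n,k}\delta^k$ for all $n,k$.

For the data in the lemma we have $\kappa_m(f),\kappa_m(f')\le C\delta^{3/16}$ and $\Gamma_m[f,f']\le C\delta^{-2}$. By Lemmas 8 and 5(b), the series (3) converges absolutely, and its terms with $n>30$ sum to $O(\delta^2)$. For large $N$, each remaining term is within $O(\delta^2)$ of a fixed combination of diagrams. Let $\mathcal W$ be the limit of the sum of these combinations, given by the Claim. Take $\mathcal Z=\exp(-\max(\mathcal W,0))$. ∎

## 9 Step 5: exchanging two models

**Tuned sequences converge.** Let $\beta_N$ be tuned, and let $N,N'$ be two large indices. Write $t=k\delta$ with $k$ large.

Run model $N$ from $f$, and let $Y_{(j)}$ be its force of infection at time $j\delta$, rounded to the lattice. Independently run model $N'$ from $f'$, and define $Y'_{(j)}$ in the same way. By Lemma 9, each of these measures has norm at most $\delta^{-1/16}$ outside an event of probability $O(\delta^2)$. Extend $\mathcal Z$ by zero and put
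$$\Phi_j=\mathbb E\,\mathcal Z_\delta(Y_{(j)},Y'_{(k-1-j)}),\qquad0\le j<k .$$

Write $\approx$ for equality up to $O(\delta^2)+o(1)$. Rounding changes the durations below by $o(1)$, which is harmless by uniform continuity. With $i=k-1-j$, Lemma 10(b) and (5) give
$$\begin{aligned}
\Phi_j&\approx\mathbb E\,Z^N_\delta(Y_{(j)},Y'_{(i)})=\mathbb E\,Z^N_{2\delta}(Y_{(j-1)},Y'_{(i)})\\
&\approx\mathbb E\,Z^{N'}_{2\delta}(Y_{(j-1)},Y'_{(i)})=\mathbb E\,Z^{N'}_\delta(Y_{(j-1)},Y'_{(i+1)})\approx\Phi_{j-1}.
\end{aligned}$$
In the same way, $\Phi_{k-1}\approx Z^N_{t_N}(f,f')$ and $\Phi_0\approx Z^{N'}_{t_{N'}}(f,f')$. So these two quantities differ by $O(\delta)+o(1)$, uniformly on norm-bounded sets. Since $\delta$ is arbitrary, the sequence is uniformly Cauchy.

Also, $\Phi_0$ has a modulus of continuity in $f$ that does not depend on $N'$ or $f'$. So the limit is uniformly continuous in $f$, and by symmetry in $f'$.

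**The sequence $\beta(m_0)+\theta$ is tuned.** The functions
$$b_N(m)=\beta(m_0)-\beta(m)=\int_{m_0}^m ds/R_s$$
are uniformly Lipschitz. Let $b$ and $b'$ be their locally uniform limits along two subsequences. By Lemma 10(a) there is a constant $c_*$ such that
$$|b'(m)-b(m)-c_*|\le C_km^{-k},$$
with $C_k$ independent of the subsequences. It suffices to show that $c_*=0$.

Suppose instead that $c_*>0$, exchanging the two subsequences if necessary. Interlace them, using $\beta(m_0)$ on the first and $\beta(m_0)-c_*$ on the second. This sequence is tuned, so $Z^N_t$ converges along it.

Apply (8) to $(af,a\phi)$ and let $a\to0$. This shows that $\tau[f,\phi]$ converges for all $f,\phi\in C_c^+$ and $t>0$. Since $\tau\le C\Gamma_{m_0}$, dominated convergence shows that $\chi$ converges. But $1/\chi=m_0$ on the first subsequence. On the second, $1/\chi\ge m_0+c_*/2$, because $R\ge1/2$. This is a contradiction. ∎

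## 10 Step 6: tightness and small masses

*Proof of Lemma 12(a).* Let $\delta=2^j/T$ be small, and let $t\in\{\delta-1/T,\,\delta\}$. Suppose $\|f\|\le\delta^{-1/16}$, and take $m=1/\delta$. Then $\Gamma_m[f,|\phi|]\le C\delta^{-1/16}$. By (10),
$$|\tau[f,\phi]-\langle f,\phi\rangle|\le C\delta^{1/2-1/16}.$$
Apply (8) to $\pm\delta^{-1/16}\phi$. Its right side is $O(\delta^{1/16})$. So Markov's inequality gives
$$\mathbb P_f\big(|\langle X^N_t,\phi\rangle-\langle f,\phi\rangle|>\delta^{1/32}\big)\le C\exp(-\delta^{-1/32}).$$

We use this at time $0$ with the given $f$. At each positive multiple $s$ of $\delta$ we use it with $\lambda J*X^N_s$, whose norm is controlled by Lemma 9. Since $\lambda-1=O(T^{-1/2})$, replacing $\lambda J*X^N_s$ by $X^N_s$ changes the integral of $\phi$ by $O(\delta^{1/2-1/16})$.

So each increment over $[s,s+\delta]$ is at most $3\delta^{1/32}$, outside an event of probability $O(\delta^2)$. Sum over $s$ in a bounded interval and over dyadic $\delta$. Chaining then gives a uniform modulus of continuity. ∎

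*Proof of Lemma 12(b).* For $0\le a\le T$ let
$$V_t(a)=T\,\mathbb E\big[1-(1-a/T)^{\xi_t}\big].$$
Then $V_t(T)=T\,\mathbb P(\xi_t>0)$. The Harris inequality gives $V_{t+t'}(a)\le V_t(V_{t'}(a))$ for lattice times.

For small lattice times $t\ge1/T$, (10) and Lemmas 8 and 5(b) give
$$\mathbb E\,\xi_t=1+O(t^{1/2}),\qquad\mathbb E\binom{\xi_t}2\ge\frac{Tt}3,\qquad\mathbb E\,\xi_t^3\le C(Tt)^2 .$$
By the Bonferroni inequality,
$$V_t(a)\le a\big(1+Ct^{1/2}-at/3+C(at)^2\big).$$
So there are $c>0$ and $a_*<\infty$ with the following property. Whenever $a_*\le a\le cT$, some lattice time $t\in[c/a,2c/a]$ has $V_t(a)\le(1-c/6)a$.

The epidemic is dominated by a Poisson($\lambda$) branching process, and $\lambda\to1$. So $V_{j_0/T}(T)\le cT$ for some fixed $j_0$ and all large $N$. From there, iterate the contraction. The times used form a geometric series, so $V_t(T)$ falls below any given $a\ge a_*$ by time $j_0/T+C/a$. ∎

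## 11 Step 7: survival

We choose constants $A$, $\Lambda$, $\epsilon$ and $m$, in that order. Let $\beta=\beta(m)+Am$, which is at most $\beta(m_0)+Am$. We use blocks of duration $t=1/m$ and side $\ell=2^jh\in[m^{-1/2},2m^{-1/2})$. Let $Q_i$, $i\in\mathbb Z$, be consecutive cubes of side $\ell$ along an axis, each made of cells. Put
$$M=\epsilon\, m\,\ell^d,\qquad n_*=m^2\ell^d\asymp1/g(m).$$

A measure on $Q_i$ is *regular* if each dyadic subcube of side $r\ge h$ has mass at most $\Lambda M(r/\ell)^{3/2}$. A *seed* is a regular measure of total mass $M$ whose density is constant on cells.

Call $Q_i$ *good* if $X^N_t$ is regular on $Q_i$ and $X^N_t(Q_i)\ge2M/J(0)$. In that case the next force of infection dominates a seed in $Q_i$.

Let $f$ be a sum of seeds in distinct cubes. Then $\kappa_m(f)\le C\Lambda\epsilon$. Also $\Gamma_m*f\le C\epsilon m$ at time $t$, with $C$ independent of $\Lambda$. Fix $k$ cubes, each adjacent to a seeded cube.

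**Mass.** Let $\phi$ equal $\epsilon m$ on the $k$ cubes and zero elsewhere. Then $\Gamma_m[f,\phi]\le C\epsilon^2n_*k$. By (8), Lemma 8 and the local central limit theorem,
$$-\log Z^N_t(f,\phi)\ge\big(ce^A-C_A\,g(m)-C_A\Lambda\epsilon\big)\,\epsilon^2n_*k$$
for large $N$. Choose $A$ with $ce^A\ge4/J(0)$. For small $\epsilon$ and large $m$, the bracket exceeds $3/J(0)$. By Markov's inequality, all $k$ cubes have mass below $2M/J(0)$ with probability at most $e^{-\epsilon^2n_*k}$.

**Regularity.** Choose a dyadic subcube $B_i$, of side $r_i$, in each of the $k$ cubes. Let
$$\phi=c'm\sum_i(\ell/r_i)^{7/4}\,1_{B_i}.$$
If $c'$ is small in terms of $A$, then $\kappa_m(\phi)\le c_A$. Also $\Gamma_m[f,\phi]\le Cc'\epsilon n_*k$. Take $\Lambda$ large in terms of $A$. By (9), all the $B_i$ violate regularity with probability at most
$$\prod_i\exp\big(-\tfrac12c'\Lambda\epsilon\, n_*(\ell/r_i)^{1/4}\big).$$
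There are $(\ell/r)^d$ subcubes of side $r$ in each cube, so we can sum over the choices of the $B_i$.

Combining the two estimates, the $k$ cubes all fail to be good with probability at most $\epsilon_0^k$, where $\epsilon_0\to0$ as $m\to\infty$.

Start from one seed. After each block, restart from seeds in the good cubes adjacent to previous seeds. By monotonicity this gives a lower bound on the epidemic. Declare a space-time block closed if its cube is adjacent to a seed and fails to be good. Conditioning layer by layer shows that any $k$ blocks are all closed with probability at most $\epsilon_0^k$.

This is the only input to the contour argument for oriented percolation [7]. For small $\epsilon_0$, that argument gives an infinite open path with probability at least $1/2$. Lemma 13 follows with $\theta_1=Am$, for any $f$ with density at least $\epsilon m$ on a large enough ball. ∎

## 12 Computing $\lambda_N$

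In $\operatorname{tr}\bar v_m$ for two sources and two sinks, every tree that closes into a directed cycle vanishes. One tree remains. In it the original source splits, and the two branches merge before the original sink. Hence, by (11) and Lemma 7,
$$1-R_m=\int(G_m*\mathsf J*G_m)(G_m-G_T)\,dz+O(g(m)^2).$$
The integral equals $-\frac12\partial_m\int(G_m-G_T)^2\,dz$. Since $T\lambda_N=\int_{m_0}^Tdm/R_m$, (1) gives
$$T(\lambda_N-1)=\frac T{2N}\sum_{j\ge1}\Big(1-\frac{m_0}T\Big)^{2j}J^{*2j}(0)+O\Big(1+\int_{m_0}^Tm^{d-4}\,dm\Big).$$
Now use $J^{*2j}(0)=(4\pi\sigma^2j)^{-d/2}(1+O(1/j))$, from [16]. For $d=2$ we have $T=\sigma^2N$, and the sum is $(4\pi\sigma^2)^{-1}\log N+O(1)$. For $d=3$ we have $T=\sigma^6N^2$, and the sum is $\sum_{j\ge1}J^{*2j}(0)+O(1/N)$. These give the expansions in Theorem 3.

## Appendix

*Proof of Lemma 1.* Suppose first that all $p_u\in[0,1]$, and fix a vertex $o$. The difference $Z(\mathcal G\setminus o)-Z(\mathcal G)$ is the probability that some open source–sink path uses $o$ and none avoids it. We explore this event, revealing one vertex at a time. First check that $o$ is open.

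Next, search backwards from $o$, depth first. That is, maintain an open path ending at $o$, and examine a new in-neighbour of its first vertex. If that neighbour is open, add it to the path. If there is no new in-neighbour, discard the first vertex. Stop when the path begins at a source.

A successful search produces an open path $\gamma$ and a set $\mathcal D$ of closed or discarded vertices. By acyclicity, all in-neighbours of a discarded vertex lie in $\mathcal D$. No open source lies in $\mathcal D$. So no open path from a source meets $\mathcal D$.

Search forwards from $o$ in the same way, until an open sink is found. This gives $\gamma'$ and $\mathcal D'$. The two searches share only the vertex $o$.

Now remove $o$, $\mathcal D$ and $\mathcal D'$. Reveal all vertices that can be reached from $\gamma\setminus o$ by open paths, together with their out-neighbours. Also reveal all vertices from which $\gamma'\setminus o$ can be reached, together with their in-neighbours. The event fails if the first set contains an open sink or the second contains an open source.

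Otherwise, no examined vertex lies on an open source–sink path avoiding $o$. If $\mathcal U$ is the set of examined vertices, the conditional probability of the event is therefore $Z(\mathcal G\setminus\mathcal U)$.

Every successful exploration sees exactly one open source $a$ and exactly one open sink $b$. Its probability is $(-s_a)(-s_b)$, times factors $1+s_u$, times a nonnegative constant. Hence
$$Z(\mathcal G)=Z(\mathcal G\setminus o)-\sum_{\mathcal U\ni o}c_{\mathcal U}\,Z(\mathcal G\setminus\mathcal U),$$
where each $c_{\mathcal U}$ is a polynomial in $s$ with nonnegative coefficients and no constant term. This is a polynomial identity, so it holds for all $s$. With $W=-\log Z$ it becomes
$$W(\mathcal G)-W(\mathcal G\setminus o)=-\log\Big(1-\sum_{\mathcal U\ni o}c_{\mathcal U}\,e^{W(\mathcal G\setminus o)-W(\mathcal G\setminus\mathcal U)}\Big).$$

We show by induction on $|\mathcal G|$ that the left side has nonnegative coefficients for every $o$. Each exponent on the right telescopes into differences of the same form for smaller graphs. So it has nonnegative coefficients, and then so does the whole right side. Finally, telescope down to $W(\emptyset)=0$. ∎

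*Proof of Lemma 2.* Consider an edge that is open with probability $1-e^{-r}$. By Russo's formula, $-\partial_rZ$ is the probability of the following event: there is no connection, an open source reaches the tail of the edge, and its head reaches an open sink.

The head is later than the tail. So this probability is also the mixed derivative of $Z$ in the sink intensity at the tail and the source intensity at the head. Sum over all edges and use (1). This gives
$$\partial_\beta Z=-h^{-2d}\int dz\sum_yJ(y)\,\partial_{a'(z)}\partial_{a(z_y)}Z .$$
Substitute $Z=e^{-W}$ and apply $\partial^S$ to obtain (4).

At $\beta=0$ the individuals are independent. Each contributes $-\log(e^b+e^{b'}-e^{b+b'})$ to $W$, where $b=-a/T$ and $b'=-a'/T$. The numbers $c_{p,q}$ are the derivatives of this function at zero. The stated values follow by differentiation, and the bound follows from Cauchy's estimate. ∎

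*Proof of Lemma 3.* The quantity $Z^N_t(f,f')$ is the probability of no connection from sources with intensity given by $f$ to sinks with intensity given by $f'$. Reversing time proves the symmetry. Given the past, the individuals at time $s$ are infected independently, with exactly the probabilities that define $\mathbb P_{Y_s}$. This proves (5).

For (6), regard the initial infections as a Poisson collection of sources. Exploring their clusters one at a time shows that the union is dominated by a sum of independent clusters. The exponential formula for Poisson processes then gives the bound. ∎

*Proof of Lemma 4.* We use the Gaussian estimates
$$|\nabla^iJ^{*j}(x)|\le C(j+1)^{-(d+i)/2}e^{-c|x|^2/(j+1)},\qquad i=0,1,2,$$
where $\nabla$ is a discrete derivative. For $i=0,1$ see [10]. The case $i=2$ follows by splitting the walk into two halves. By the symmetry of $J$, a difference in $j$ is a combination of second differences in $x$.

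(a) The first two bounds follow directly from these estimates and the definition of $H_m$. The set $\{|z|\le r\}$ has measure $O(r^{d+2})$. Summing over dyadic shells gives $\int H_m\le C/m$ and $\int|z|^2H_m\le C/m^2$. Because $d<4$, it also gives $\|H_m\|_{3/2}^3\le Cg(m)$. Young's inequality gives the last bound.

(b) One of $|z|,|z'|$ is at least $|z+z'|/2$, and $H_m$ is decreasing and doubling.

(c) In $\int H_s(w)H_m(z-w)\,dw$, the region $|z-w|\ge|z|/2$ contributes at most $CH_m(z)/s$. The rest contributes at most
$$CH_s(z)\min(|z|^2,1/m)\le CH_m(z)/s.$$
If $\sqrt m|z|\le1$, dyadic shells give $H_m*H_m\le C|z|^{2-d}\log(2/(\sqrt m|z|))$. This proves the second bound. Integrating it over the mass proves the third.

(d) The first claim follows from (c). For the second, expand $U_{s,m}*U_{s,m}$. The only term not covered by (c) is $(s-m)^2\,\Psi*F$, where $\Psi=(\mathsf J*G_m)^{*2}$.

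Since $G_m*G_m=(t+1/T)\,G_m$, we have $\Psi\le C|z|^2H_m$. By the Gaussian estimates, the discrete time derivative and the second space derivatives of $\Psi$ are $O(H_m)$. Let $\check w$ be the reflection of $w$ in space. Then
$$\Psi*F(z)=\int F(w)\Big[\tfrac12\Psi(z-w)+\tfrac12\Psi(z-\check w)-\Psi(z)\Big]dw .$$

For $|w|\le|z|/4$ the bracket is $O(|w|^2H_m(z))$. For $|w|>|z|/4$ each term has this bound, unless its argument has length less than $|z|/2$. These contributions integrate to $O(s^{-2}H_m(z))$. The excluded region contributes at most
$$CH_s(z)\min(|z|^4,m^{-2})\le Cs^{-2}H_m(z).$$
All the kernels vanish for $t<0$, so $H_m$ may be replaced by $\Gamma_m$.

(e) Let $j\ge1$. One of the $j+1$ displacements has length at least $|z|/(j+1)$. Its factor is at most $C(j+1)^{d+5}\Gamma_m(z)$. For any $a>0$, the other factors integrate to at most
$$e^{aA}\,\frac Cm\Big(\int e^{-amt}\,\mathsf J*\Gamma_m\Big)^{j-1}.$$
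The kernel $\mathsf J*\Gamma_m$ is supported in $t\ge1/T$, and its spatial integral is $O(\log(2+1/(mt)))$. So the last integral is $o(1/m)$ as $a\to\infty$, uniformly in $m$ and $N$. ∎

*Proof of Lemma 5.* (a) Gluing joins two leaf edges into one, so the first bound follows from Lemma 4(c).

A trace joins two leaf edges of the same tree. This creates one cycle, in which one edge is bounded by $C\Gamma_m*\Gamma_m$. If the cycle is directed, the term vanishes, because $\mathsf J$ strictly advances time.

Otherwise the cycle contains a directed path from a splitting vertex to a merging vertex. Hence it contains an edge $u\to u'$ with $u$ splitting and $u'$ merging. Deleting that edge and suppressing $u$ and $u'$ leaves a binary tree on $S$.

Suppose the cycle has length at least three. Bound the traced edge by $Cm^{-1}\Gamma_m$. Apply Lemma 4(b) to the two other edges at $u$, and to the two other edges at $u'$. This produces the edges of the smaller tree. The remaining integral over $u,u'$ is at most $C\sup H_m^{*3}\le Cg(m)$.

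Suppose the cycle has length two. Then there is a path $a\to u\to u'\to b$ of ordinary edges, and the traced edge runs parallel to the middle one. The longest of the three ordinary edges is bounded by $C\Gamma_m(b-a)$. The remaining factors integrate to at most $C\sup H_m^{*3}\int H_m\le Cg(m)/m$.

(b) If $n\ge3$, some vertex is adjacent to two leaves. One of these leaves is either a source at a merging vertex or a sink at a splitting vertex. Integrate over that leaf and that vertex, and apply Lemma 4(b) to the other two edges. We get a binary tree with one leaf fewer, times $C\kappa_m(f)$ or $C\kappa_m(f')$. Repeat until one edge is left. There are at most $2^n(2n-5)!!\le C^np!\,q!$ binary trees on $S$. ∎

*Proof of Lemma 6.* (a) At $\beta=0$ we have $K'=0$, so only the tree with one internal vertex contributes. It gives the initial value in Lemma 2. Differentiating a leaf edge gives a leg term. Differentiating any other edge gives a gluing of two smaller trees, and each such gluing arises exactly once.

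If $\mathsf t=\tau$, then $v$ is a subsolution of the same equation, because $\operatorname{tr}v\ge0$ by Lemma 1. All kernels are nonnegative, so $v\le\Theta$ by induction on $n$.

(b) Consider a vertex with $p$ incoming and $q$ outgoing edges. It can be resolved into a binary tree in at least $(p-1)!\,(q-1)!$ ways, by first merging and then splitting. Putting $G_T=\mathbf 1/T$ on the $p+q-3$ new edges produces the factor $T^{3-p-q}$.

Now $c_{p,q}\le C^{p+q}(p-1)!\,(q-1)!$ and $G_T\le C\Gamma_m$. Each binary tree on $S$ resolves at most $2^n$ trees. The bound follows. ∎
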